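\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\adsum}{\sideset{}{^*}\sum}

\begin{document}

\title[Isogeny estimates and the Zilber--Pink conjecture]{Isogeny estimates without heights and the Zilber--Pink conjecture for points of odd degree on $Y(1)^n$}
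\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
We prove the Zilber--Pink conjecture for the points of odd degree on any subvariety of $Y(1)^n$ defined over $\Qbar$. More generally, we treat all points whose coordinates have bounded level in the sense of Elkies. There is no condition on the dimension, the degrees or the boundary of the subvariety. The proof rests on a bound for the minimal degree of an isogeny between elliptic curves without complex multiplication. It is polynomial in the degree of the field and in the level, and does not involve the height. Finally, we deduce a uniform Mordell--Lang theorem for isogeny classes of bounded level.

{\flushleft
\textbf{Keywords:} Modular polynomials, modular curves, isogenies, heights, unlikely intersections.\\
\textbf{Mathematics Subject Classification:} 11G05, 11G18, 11G50, 14G40.}
\begin{center}
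---------
\end{center}

\section{Introduction}

Isogenies between elliptic curves are encoded by the modular polynomials $\Phi_N\in\BZ[X,Y]$. The size of these polynomials is well understood: Breuer, Gij\'on G\'omez and Pazuki \cite{BGP} bound it explicitly on both sides, and compare it with heights of Hecke points and with arithmetic invariants of $X_0(N)$. Much less is known about their zeros. How small can the degree of an algebraic solution of $\Phi_N(a,b)=0$ be? How many such equations can hold at a point of a given variety?

The Zilber--Pink conjecture predicts the answer to the second question. Identify $Y(1)$ with the $j$-line. A \emph{weakly special} subvariety of $Y(1)^n$ is an irreducible component of a set defined by equations $\Phi_N(X_i,X_k)=0$ and $X_i=a$. It is \emph{special} if the constants $a$ can be taken to be CM invariants. For an irreducible $W\subset Y(1)^n$, let $\langle W\rangle$ be the smallest special subvariety containing $W$, and put
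\[
\dfc(W)=\dim\langle W\rangle-\dim W.
\]
An irreducible subvariety $W$ of $V$ is \emph{optimal} if every strictly larger one has strictly larger defect. The conjecture says that $V$ has finitely many optimal subvarieties.

The case of defect $0$ is Pila's theorem on the Andr\'e--Oort conjecture \cite{Pil}. Habegger and Pila \cite{HP2}, together with Pila and Tsimerman \cite{PT}, reduced the general case to a lower bound for the Galois orbits of optimal points. Such a bound was proved in \cite{HP1} for asymmetric curves, and in \cite{DO,DOP} for curves meeting the boundary in prescribed ways. Most recently, Papas \cite{Pap} settled the case of all curves in $Y(1)^3$. These proofs bound the height of the points by using the geometry of the curve, and then apply the isogeny estimates of Masser and W\"ustholz \cite{MW}. To our knowledge, no such height bound is available for a general $V$ of dimension at least $2$, or even for all curves in $Y(1)^4$.

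We obtain large Galois orbits without using $V$ at all. If $a,b$ are isogenous non-CM invariants, let $\deg(a,b)$ be the unique $N$ with $\Phi_N(a,b)=0$. Following Elkies \cite{Elk}, define the \emph{level} $M(a)$ of a non-CM $a\in\Qbar$ as the product of the primes $\ell$ such that $\ord_\ell\deg(a,a')$ is odd for some Galois conjugate $a'$ isogenous to $a$. For CM invariants put $M(a)=1$. The level depends only on the isogeny class. It equals $1$ if $a$ has odd degree, or if $a$ is isogenous to none of its other conjugates (Lemma \ref{level}).

\begin{theorem}\label{thm:ZP}
Let $V\subset Y(1)^n$ be an irreducible subvariety defined over $\Qbar$, and let $M\geq1$. Only finitely many optimal subvarieties of $V$ have all their constant coordinates of level at most $M$.

In particular, suppose that $V$ lies in no proper special subvariety. Then the points of $V$ which lie on special subvarieties of codimension greater than $\dim V$, and whose coordinates have odd degree over $\BQ$, are not Zariski dense in $V$.
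\end{theorem}

The degrees of the points are not assumed to be bounded. The theorem stops short of the full conjecture because of the bound on the level, to which we return in Section \ref{sec:remains}. The arithmetic input is the following answer to the first question.

\begin{theorem}\label{thm:isog}
There is an absolute constant $c$ with the following property. Let $a,b\in\Qbar$ be isogenous non-CM invariants, each of degree at most $d$.
\begin{enumerate}
\item[(a)] Some conjugate $a'$ of $a$ is isogenous to $b$ and satisfies $\deg(a',b)\leq(2d)^c$.
\item[(b)] One has $\deg(a,b)\leq(2d)^{2c}M(a)$.
\end{enumerate}
\end{theorem}

For instance, over a field of odd degree $d$, a rational cyclic isogeny of a non-CM elliptic curve has degree at most $(2d)^{2c}$. Boundedness for $d=1$ goes back to Mazur \cite{Maz}. For $\BQ$-curves of odd degree it is due to Cremona and Najman \cite{CN}; see \cite{BD} for partial results in general degree.

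The main idea is to play Mumford's inequality \cite{Mum} against the vanishing of central $L$-values. The trace $D$ of a point of $X_0(N)$ is a rational point of $J_0(N)$, so it is torsion in the winding quotient of Merel \cite{Mer}. We turn this into an identity which says that $D$ pairs positively with Hecke translates of its Fricke image $wD$. Mumford's inequality forbids this, unless the two divisors have a point in common. The closest earlier work is that of Parent \cite{Par}, who used Mumford's inequality and the winding quotient to bound, under a conjecture of Brumer, the height of quadratic points on $X_0(p)$. The last step, which confronts a height bound with an isogeny estimate, follows Bilu and Parent \cite{BP}.

Section \ref{sec:prelim} contains the preliminaries. Theorem \ref{thm:isog} is proved in Section \ref{sec:isog}, and Theorem \ref{thm:ZP} in Section \ref{sec:ZP}.

\medskip

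In Section \ref{sec:ML} we deduce a uniform version of the modular Mordell--Lang theorem of \cite{HP1}. Uniformity in the isogeny classes is predicted by the Zilber--Pink conjecture \cite{PilBook}, and was proved for transcendental classes by Freitag and Scanlon \cite{FS}.

\begin{theorem}\label{thm:ML}
Given $n,D,M\geq1$ there is $B$ with the following property. Let $V\subset\BC^n$ be an irreducible subvariety of degree at most $D$, and let $\Sigma_1,\dots,\Sigma_n\subset\Qbar$ be isogeny classes of level at most $M$. Then $V\cap(\Sigma_1\times\dots\times\Sigma_n)$ is covered by at most $B$ weakly special subvarieties contained in $V$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

In this section and the next, implied constants are absolute.

\subsection{The level}
A non-CM isogeny class $\Sigma\subset\Qbar$ is the restricted product of the Bruhat--Tits trees $\mathcal T_\ell$, and $\ord_\ell\deg(a,b)$ is the distance in $\mathcal T_\ell$. The stabiliser $\CG$ of $\Sigma$ in $\Gal(\Qbar/\BQ)$ preserves degrees, so it acts on each $\mathcal T_\ell$ by isometries. The next lemma is Elkies' argument \cite{Elk}; see also \cite{CN}.

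\begin{lemma}\label{level}
The level is constant on $\Sigma$, and equals $1$ if some element of $\Sigma$ has odd degree. For each $a\in\Sigma$ there is $o\in\Sigma\cap\BQ(a)$ such that $\deg(o',o'')$ divides $M(a)$ for all $o',o''\in\CG o$.
\end{lemma}

\begin{proof}
A tree is bipartite. Hence $\chi_\ell(\sigma)=\ord_\ell\deg(a,\sigma a)\bmod 2$ is a homomorphism $\CG\to\BZ/2\BZ$ which does not depend on $a$. It is non-trivial exactly when $\ell\mid M(a)$. It vanishes on the stabiliser of $a$, whose index in $\CG$ divides the degree of $a$. This proves the first assertion.

The image of the finite set $\CG a$ in $\mathcal T_\ell$ has a centre, which is fixed by $\CG$. This centre is a vertex or the midpoint of an edge. In the second case the image has odd diameter, so $\ell\mid M(a)$. Let the $\ell$-component of $o$ be the centre in the first case, and the end of the edge nearer to $a$ in the second. The stabiliser of $a$ fixes $o$, and $o$ has the required property.
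\end{proof}

\subsection{The curve and its correspondences}
Let $N$ be a large multiple of $4$. Put $\Gamma=\Gamma_0(N)$ and $X=X_0(N)$. Let $g$ be the genus of $X$, $J$ its Jacobian and $w$ the Fricke involution. The function $t=\eta(z)^8/\eta(4z)^8=q^{-1}-8+\cdots$ is a coordinate on $X_0(4)$, and
\[
j=\frac{(t^2+256t+4096)^3}{t^4(t+16)}.
\]
The map $t:X\to\mathbb P^1$ has degree $\delta=\psi(N)/6$, where $\psi(N)=N\prod_{p\mid N}(1+1/p)$. It is unramified outside the cusps, which are the points above $0$, $-16$ and $\infty$. The ramification index $e_c$ at a cusp $c$ divides $N$. If $\nu$ is the number of cusps, then
\begin{equation}\label{genus}
2g-2=\delta-\nu,\qquad \delta\geq N/4,\qquad \nu\leq 6\delta/\sqrt N,
\end{equation}
the last inequality being proved in \cite[\S6.1]{BGP}.

For $x\in X(\Qbar)$ let $h(x)$ be the Weil height of $t(x)$, so that $j(x)$ has height $6h(x)+O(1)$. If $j(x)$ and $j(y)$ are linked by an isogeny of degree $m$, then by \cite[Theorem 1.1]{Paz}
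\begin{equation}\label{pazuki}
|h(x)-h(y)|\ll\log 2m.
\end{equation}
We send a point $x$ to the class of $x-\infty$ in $J(\Qbar)\otimes\BR$, and extend linearly to divisors. Cusps go to $0$ by the Manin--Drinfeld theorem, and so do the fibres of $t$. We write $\langle\cdot,\cdot\rangle$ for the N\'eron--Tate pairing.

Let $R$ be the ring of integer $2\times2$ matrices with lower left entry divisible by $N$, and $R_m$ the subset of determinant $m\geq1$. Define the correspondence
\[
Z(m)z=\sum_{\gamma\in\Gamma\backslash R_m}\gamma z .
\]
It sends $(E,C)$ to the sum of the $(E/H,C')$, where $H$ has order $m$ and $C'$ is a cyclic subgroup of order $N$ containing the image of $C$. It is therefore defined over $\BQ$. It commutes with $w$, which normalises $R$. Sorting the groups $H$ by $e=\#(H\cap C)$ gives, uniformly in $N$,
\begin{equation}\label{degZ}
\deg Z(m)\leq\sum_{e\mid m}\psi(e)\sigma_1(m/e)\leq m^{1+o(1)}.
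\end{equation}
The two projections of a Hecke correspondence have the same degree. This degree therefore bounds its operator norm, both for $\langle\cdot,\cdot\rangle$ and for the Riemann form of $J$.

For non-cuspidal $x,y$, let $m(x,y)$ be the least $m$ with $x\in Z(m)y$, or $\infty$ if there is none. We shall use three properties.
\begin{enumerate}
\item[(Z1)] $Z(m)y\leq Z(mk^2)y$ as divisors, for every $k\geq1$.
\item[(Z2)] If $x\in Z(m')y$, then $Z(m)y\leq Z(mm')x$.
\item[(Z3)] If $x$ is not CM, its multiplicity $c_m(x,y)$ in $Z(m)y$ is $1$ when $m=k^2m(x,y)$ for some integer $k$, and $0$ otherwise.
\end{enumerate}
The first follows by multiplying matrices by $k$, and the second holds because $R$ is stable under adjugation. For the third, lift $x,y$ to the upper half-plane $\BH$. The elements of $R$ sending $y$ to $x$ form, with $0$, a cyclic group.

\subsection{Two identities}
The series $\sum_m\langle x,Z(m)y\rangle q^m$ is a cusp form, as in the work of Gross and Zagier \cite{GZ}. We need its exact behaviour under $w$, old forms included. We obtain this from the classical theta lift attached to $R$; see \cite{KNS} for similar computations.

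\begin{lemma}\label{identities}
\begin{enumerate}
\item[(a)] In $\End(J)\otimes\BR$ one has $\displaystyle\sum_{m\geq1}e^{-2\pi m/\sqrt N}\,Z(m)(1+w)=0$.
\item[(b)] For $D\in J(\BQ)\otimes\BR$ and every $A>0$,
\[
\sum_{m\geq1}\frac{e^{-2\pi m/A}}{m}\,Z(m)D=\sum_{m\geq1}\frac{e^{-2\pi mA/N}}{m}\,Z(m)wD.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a real matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $\alpha=\frac12(a+d+i(b-c))$ and $\beta=\frac12(a-d+i(b+c))$, so that $\det\gamma=|\alpha|^2-|\beta|^2$. For $\tau\in\BH$, a lattice $L$ and $u_1,u_2\in\SL_2(\BR)$, set
\[
\phi_\tau(\gamma)=\mathrm{Im}(\tau)\,\alpha^2e^{2\pi i(\tau|\alpha|^2-\bar\tau|\beta|^2)},\qquad
\Theta_L(\tau)=\sum_{\gamma\in L}\phi_\tau(u_1^{-1}\gamma u_2).
\]
The lattice $(R,\det)$ has signature $(2,2)$, level $N$ and discriminant $N^2$. By Poisson summation \cite[Theorem 4.1]{Bor}, $\Theta_R$ has weight $2$ for $\Gamma$, and $\Theta_R(-1/\tau)=N^{-1}\tau^2\Theta_{R^\vee}(\tau)$. View $w$ as an element of $\SL_2(\BR)$. Then $R^\vee=N^{-1/2}wR$, whence
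\begin{equation}\label{poisson}
\Theta_R(-1/N\tau)=N\tau^2\,\Theta_{wR}(\tau).
\end{equation}

Let $f\in S_2(\Gamma)$ and $\tilde f(u)=(f|_2u)(i)$. Integrate $\tilde f(u_1)\Theta_R$ over $u_1\in\Gamma\backslash\SL_2(\BR)$ and unfold, which is allowed because $\tilde f$ decays exponentially. The orbits of determinant $0$ contribute nothing, since $f$ is cuspidal. An orbit $\Gamma\gamma$ of determinant $m>0$ contributes
\[
\int_{\SL_2(\BR)}\tilde f(u_0u^{-1})\,\phi_\tau(\sqrt m\,u)\,du,\qquad u_0=m^{-1/2}\gamma u_2 .
\]
Let $k_\theta$ be the rotation with $\alpha(uk_\theta)=e^{i\theta}\alpha(u)$. As $f$ is holomorphic, $\tilde f(u_0k_\theta^{-1}u^{-1})$ is a series in $e^{-2i\theta},e^{-4i\theta},\dots$, with first coefficient $\tilde f(u_0)\alpha(u)^{-2}$. Replace $u$ by $uk_\theta$ and average over $\theta$. The contribution becomes
\[
\tilde f(u_0)\,e^{2\pi im\tau}\,m\,\mathrm{Im}(\tau)\int e^{-4\pi m\,\mathrm{Im}(\tau)|\beta(u)|^2}du=\kappa\,\tilde f(u_0)\,e^{2\pi im\tau}.
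\]
Here $\kappa>0$ is a constant, because $|\beta|^2$ pushes Haar measure forward to a multiple of Lebesgue measure. For $m<0$ the same average picks out the coefficient of $e^{2i\theta}$, which is $0$.

Thus for every $z\in\BH$ the series $F(\tau)=\sum_m(f|Z(m))(z)\,e^{2\pi im\tau}$ has weight $2$ for $\Gamma$. Its coefficients grow polynomially, so it is a holomorphic modular form. Put $\CZ(y)=\sum_mZ(m)e^{-2\pi my}$. The algebra $\End(J)\otimes\BR$ acts faithfully on $S_2(\Gamma)$. So \eqref{poisson}, with the same unfolding for $wR$, gives
\begin{equation}\label{fricke}
\CZ(1/Ny)=-Ny^2\,\CZ(y)\,w .
\end{equation}
Part (a) is the case $y=N^{-1/2}$.

For $p\nmid N$ we have $Z(p)=T_p$ and $Z(p)Z(m)=Z(m)Z(p)=Z(pm)+pZ(m/p)$. So if $f$ is a combination of the $f_0(kz)$ for a newform $f_0$, then $F$ has the Hecke eigenvalues of $f_0$ and is a combination of the $f_0(k\tau)$. It follows that $\int_0^\infty\CZ(y)\,dy$ kills every isotypic factor of $J$ for which $L(f_0,1)=0$. The other factors have finitely many rational points, by the theorem of Kolyvagin--Logach\"ev and Kato \cite{KL}, \cite[Corollary 14.3]{Kat}. Hence $\int_0^\infty\CZ(y)D\,dy=0$. Splitting the integral at $y=1/A$ and using \eqref{fricke} gives (b).
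\end{proof}

\section{Proof of Theorem \ref{thm:isog}}\label{sec:isog}

\subsection{Strategy of proof}
For each place $v$ of $\BQ$ let $X_v$ be the analytic curve over $\BC_v$, in the sense of Berkovich if $v$ is finite. We use potential theory on $X_v$ as in \cite{Thu,CL}, normalised so that $dd^c\log|z|$ is the Dirac mass $\mathbf 1_0$. Let $\mu_v$ be $1/\delta$ times the pull-back by $t$ of the uniform measure on the unit circle, or of the Dirac mass at the Gauss point. Let $G_v(x,y)$ be the symmetric Green function defined by
\[
dd^cG_v(\cdot,y)=\mu_v-\mathbf 1_y,\qquad \int G_v(\cdot,y)\,d\mu_v=0 .
\]
Summing over a fibre of $t$, with multiplicities, gives
\begin{equation}\label{push}
G_v(x,t^*b)=\log^+|t(x)|_v+\log^+|b|_v-\log|t(x)-b|_v,\qquad G_v(x,t^*\infty)=\log^+|t(x)|_v .
\end{equation}
For points defined over a number field $K$, we write $\sum^*_v$ for the sum over all $v$ of the average over the embeddings $K\to\BC_v$. For $x\neq y$ put $I(x,y)=\sum^*_vG_v(x,y)$. On divisors of degree $0$ with disjoint supports, N\'eron's formula says that $\langle\cdot,\cdot\rangle=-I(\cdot,\cdot)$. Apply this to $x-t^*a/\delta$ and $y-t^*b/\delta$, for general $a,b$, and use \eqref{push}. We get
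\begin{equation}\label{neron}
\langle x,y\rangle=\frac{h(x)+h(y)}{\delta}-I(x,y)\qquad(x\neq y).
\end{equation}
Set
\[
\eps_v=-\inf G_v\geq0,\qquad \eps=\sum_v\eps_v,\qquad \CE=\delta\eps+\log N .
\]
The bound $I(x,y)\geq-\eps$ is our form of Mumford's inequality. Our aim is the following statement, in which $\eta=1/400$.

\begin{prop}\label{main}
Let $N$ be a sufficiently large multiple of $4$. Let $x\in X(\Qbar)$ be a non-cuspidal non-CM point of degree at most $N^\eta$, with $h(x)\geq N^{1/3}\CE$. Then some conjugate $x'$ of $x$ satisfies $m(x',wx)\leq N^{1-\eta}$.
\end{prop}

We shall pair the identity of Lemma \ref{identities}(b) with the trace $D$ of $x$. Mumford's inequality bounds the right-hand side from above. To bound the left-hand side from below, we need to know that $\langle x,x\rangle$ is large and that distinct points are nearly orthogonal. We first estimate $\CE$.

\subsection{Lower bounds for the Green functions}
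At a finite place, the Tate curve shows that the locus $|j|_v>1$ is a disjoint union of open discs $U_c$, one for each cusp $c$. Each has a coordinate $z$ with $|z|_v<1$, which is a root of the Tate parameter, and the map to $X_0(4)$ is $z\mapsto z^{e_c}$. At the infinite place, let $U_c$ be the component containing $c$ of the set where $|t|<\frac12$, $|t+16|<1$ or $|t|>32$. Define $z$ there by $z^{e_c}=2t$, $t+16$ or $32/t$ respectively. In all cases $U_c$ is disjoint from the support of $\mu_v$.

\begin{lemma}\label{green}
One has $\CE\ll N^2$. If $N=4\ell$ with $\ell$ an odd prime, then $\CE\ll\log N$.
\end{lemma}

\begin{proof}
The function $G_v$ is superharmonic in each variable off the support of $\mu_v$. So it suffices to bound it from below when both variables lie in that support.

\emph{The infinite place.} Let $K_s(x,y)$ be the heat kernel of $\Gamma\backslash\BH$, a surface of area $2\pi\delta$. As in \cite{JK}, put
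\[
G^{\rm hyp}(x,y)=2\pi\int_0^\infty\Big(K_s(x,y)-\frac1{2\pi\delta}\Big)ds,\qquad a(x)=\int G^{\rm hyp}(x,\cdot)\,d\mu_\infty .
\]
Then $G_\infty(x,y)=G^{\rm hyp}(x,y)-a(x)-a(y)+\int a\,d\mu_\infty$. Indeed, both sides have the same Laplacian and the same mean. Near a cusp the right-hand side is harmonic and square-integrable, so it extends across the cusp.

The sum of $K_s(x,\cdot)$ over a fibre of $t$ is the heat kernel of level $4$, and $|t|=1$ is a fixed compact subset of $Y_0(4)$. Hence $a\ll1/\delta$ and $K_1(x,x)\ll1$ on the support of $\mu_\infty$. By Selberg \cite{Sel}, the spectrum on the complement of the constants is at least $3/16$. On the support of $\mu_\infty$ we therefore have $K_s-1/(2\pi\delta)\ll e^{-3s/16}$ for $s\geq1$. Use this for $s\geq6\log\delta$, and use $K_s\geq0$ for smaller $s$. The result is $\eps_\infty\ll(\log N)/\delta$.

\emph{The finite places.} The support of $\mu_v$ consists of the boundary points $\zeta_c$ of the discs $U_c$ with $t(c)=\infty$. For $x,y$ in such a disc,
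\begin{equation}\label{disc}
G_v(x,y)=G_v(\zeta_c,\zeta_c)-\log|z(x)-z(y)|_v .
\end{equation}
Let $P_c=t^*\infty-e_c\cdot c$. By \eqref{push} and \eqref{disc} we have $e_cG_v(\zeta_c,\zeta_c)=-G_v(c,P_c)$. By \eqref{neron} we have $I(c,P_c)=0$. The function $G_\infty(\cdot,P_c)=\log^+|t|-e_cG_\infty(\cdot,c)$ is harmonic on $U_c$, and is at most $\log32+e_c\eps_\infty$ on its boundary. Combining these facts gives
\begin{equation}\label{diag}
\adsum_{v<\infty}G_v(\zeta_c,\zeta_c)\leq\log32+\eps_\infty\ll1 .
\end{equation}
Now $G_v(\zeta,\zeta')$ is the energy pairing of $\mathbf 1_\zeta-\mu_v$ and $\mathbf 1_{\zeta'}-\mu_v$, so this kernel is positive semi-definite. Hence $\eps_v\leq\sum_cG_v(\zeta_c,\zeta_c)$. Summing \eqref{diag} over $c$ gives $\sum_{v<\infty}\eps_v\ll\nu$, and so $\CE\ll\delta\nu\ll N^2$.

If $\mu_v$ is a Dirac mass, then $\eps_v=0$. This is the case for $v\nmid N$, since $X$ has good reduction \cite{KM}. Now let $N=4\ell$, so that $X$ is given over $X_0(4)$ by $\Phi_\ell(j,Y)=0$. Modulo $2$ we have $j\equiv t$, and $\Phi_\ell$ is absolutely irreducible, so $\eps_2=0$. Modulo $\ell$ we have $\Phi_\ell\equiv(j^\ell-Y)(j-Y^\ell)$. So $\mu_\ell$ is supported on two points $\zeta,\zeta'$, with masses in the ratio $1:\ell$. There are two cusps above $t=\infty$, so $G_\ell(\zeta,\zeta)\ll1$ by \eqref{diag}. Then $G_\ell(\zeta,\zeta')=-G_\ell(\zeta,\zeta)/\ell$ gives $\eps_\ell\ll1/\ell$.
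\end{proof}

\subsection{The height of one point}

\begin{lemma}\label{onepoint}
Let $x\in X(\Qbar)$ be non-cuspidal.
\begin{enumerate}
\item[(a)] One has $\langle x,x\rangle\geq\frac{2g}{\delta}h(x)-O(\CE)$.
\item[(b)] If $t(x)^k=1/N$ with $2^k\geq N$, then $\langle x,x\rangle\ll\CE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_v(x)$ be the sum of the $G_v(x,x')$ over the $\delta-1$ other points $x'$ of the fibre of $t$ through $x$. This fibre has class $0$, so \eqref{neron} gives
\begin{equation}\label{fibre}
\langle x,x\rangle=\adsum_vS_v(x)-\frac{2\delta-2}{\delta}h(x).
\end{equation}
Put $\lambda_v(x)=\sum_ce_cG_v(x,c)$, the sum being over all cusps. By \eqref{push}, $\sum^*_v\lambda_v(x)=3h(x)+\log16$. Let $\kappa_v=1$ for $v\in\{2,\infty\}$ and $\kappa_v=0$ otherwise. Then $\lambda_v=-e_c\log|z|_v+O(\kappa_v)$ on $U_c$, and $\lambda_v=O(\kappa_v)$ outside the discs.

(a) We claim that
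\[
S_v(x)+\sum_cG_v(x,c)\geq\lambda_v(x)-4\delta\eps_v-\log^+|N|_v-O(\kappa_v).
\]
The left-hand side has at most $4\delta$ terms, each at least $-\eps_v$. This proves the claim outside the discs. If $x,y\in U_c$, the minimum principle shows that $G_v(x,y)+\eps_v$ is at least the Green function of the disc, namely
\[
-\log|z(x)-z(y)|_v\quad(v<\infty),\qquad -\log\left|\frac{z(x)-z(y)}{1-z(x)\overline{z(y)}}\right|\quad(v=\infty).
\]
Sum this over $y=c$ and over the points with $z(y)=\omega z(x)$, where $\omega^{e_c}=1$ and $\omega\neq1$. The sum is at least $-e_c\log|z(x)|_v-\log|e_c|_v$, which proves the claim.

By \eqref{neron}, $\sum_cI(x,c)=\nu h(x)/\delta+O(1)$. Adding the claim over all places and using \eqref{fibre} and \eqref{genus} gives (a).

(b) By \eqref{push}, $S_v(x)$ is the limit of $G_v(x,t^*t(y))-G_v(x,y)$ as $y\to x$.

Let $v\nmid N$ be finite. On the smooth model, $t$ is \'etale away from the cusps and tamely ramified along them, so $S_v(x)\leq\lambda_v(x)$. If $v\mid N$, then $|t(x)|_v>1$ and $1/t\in q+q^2\BZ[[q]]$ with $q=z^{e_c}$. So \eqref{disc} gives
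\[
S_v(x)\leq-\log|e_cz(x)^{e_c-1}|_v\leq\lambda_v(x)-\log|N|_v+O(\kappa_v).
\]
At infinity we have $\frac12\leq|t(x)|\leq1$, so the disc of radius $\frac14$ about $t(x)$ lifts isomorphically. On the lift, the function $G_\infty(x,y)+\log|t(x)-t(y)|-\delta^{-1}\log^+|t(y)|$ of $y$ is harmonic. The minimum principle gives $S_\infty(x)\leq\eps_\infty+O(1)$. Since $h(x)\leq\log2$, part (b) follows from \eqref{fibre}.
\end{proof}

\subsection{Pairs of points}
From now on $x$ is non-cuspidal and non-CM. For non-cuspidal $y$ put
\[
\iota_m(x,y)=\sum_{y'\in Z(m)y,\ y'\neq x}\big(I(x,y')+\eps\big),
\]
a sum of non-negative terms counted with multiplicity. By \eqref{neron} and \eqref{pazuki},
\begin{equation}\label{expand}
\begin{gathered}
\langle x,Z(m)y\rangle=c_m(x,y)\langle x,x\rangle-\iota_m(x,y)+r_m,\\
0\leq r_m\ll\frac{\deg Z(m)}{\delta}\big(h(x)+h(y)+\CE+\log m\big).
\end{gathered}
\end{equation}
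The first lemma is useful when $m(x,y)$ is large, the second when it is small.

\begin{lemma}\label{far}
For $m\leq\sqrt N$ one has
\[
\frac{\iota_m(x,y)}{\sqrt m}\ll\frac{h(x)+h(y)+\CE}{N^{1/5}}+\frac{\langle x,x\rangle}{\sqrt{m(x,y)}}+\frac{\langle x,x\rangle}{\sqrt{m(x,wy)}} .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{identities}(a) to $y$, pair with $x$, and insert \eqref{expand}. Use \eqref{degZ} for the terms $r_k$ and (Z3) for the terms $c_k$, and discard the non-negative terms $\iota_k(x,wy)$. We find
\[
\sum_{k\geq1}e^{-2\pi k/\sqrt N}\iota_k(x,y)\leq N^{o(1)}\big(h(x)+h(y)+\CE\big)+N^{1/4}\left(\frac{\langle x,x\rangle}{\sqrt{m(x,y)}}+\frac{\langle x,x\rangle}{\sqrt{m(x,wy)}}\right).
\]
By (Z1), $\iota_{mk^2}\geq\iota_m$ for all $k$. So the left-hand side is $\gg N^{1/4}m^{-1/2}\iota_m(x,y)$.
\end{proof}

\begin{lemma}\label{near}
For $m\leq N$ one has $\iota_m(x,x)\ll m^4\big(N^{-1/6}h(x)+\CE\big)$.
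\end{lemma}

\begin{proof}
Let $T$ be $Z(m)$, with the diagonal removed if $m$ is a square. Let $s\ll m^2$ be its degree and $F$ its intersection with the diagonal, a divisor on $X$. By (Z3), $x$ is not in $F$.

We first bound $F$. A branch of $T$ through a pair of cusps $(c,c)$ has the form $(z^a,\omega z^b)$ with $\omega$ a root of unity. So each cusp has multiplicity at most $s$ in $F$. The other intersections are transversal. They come from triples $(E,C,\alpha)$ with $\alpha\in\End(E)\setminus\BZ$ of degree $m$ and $\alpha C\subset C$. There are $O(m^2)$ pairs $(E,\alpha)$, and $j(E)$ has height $O(m)$. For each pair, the groups $C$ are the zeros in $\mathbb P^1(\BZ/N\BZ)$ of a binary quadratic form with non-zero discriminant of size at most $4m$. There are $O(3^{\omega(N)}\sqrt m)$ of them, where $\omega(N)$ counts the prime factors of $N$. Thus the non-cuspidal part of $F$ has degree at most $m^3N^{o(1)}$.

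Apply \eqref{neron} to the cusps of $F$. Apply Lemma \ref{far}, with $m=1$, to its CM points, which are not isogenous to $x$. With \eqref{genus}, this gives
\begin{equation}\label{IF}
I(x,F)\ll m^4N^{-1/6}\big(h(x)+\CE\big),\qquad \deg F\ll m^3\delta .
\end{equation}

Next consider the function $B(y)=s\langle y,y\rangle-\langle y,Ty\rangle$ on $X(\Qbar)$. As $T$ has norm at most $s$, it is the restriction of the canonical height of a symmetric nef $\BQ$-line bundle on $J$. The canonical metrics of this bundle are semipositive: see \cite{Zha} for the ample case, and pass to the limit. The canonical class of $X$ is cuspidal, so the restriction of the bundle to $X$ has class $F+(2g-2)s\cdot\infty$. Let $k_0\ll m^3\delta$ be its degree. The functions $G_v$ define a second metric on it, with curvature $k_0\mu_v$. Comparing the two metrics gives
\begin{equation}\label{compare}
B(y)=I(y,F)+\frac{(2g-2)s}{\delta}h(y)+\adsum_v\varphi_v(y)\qquad(y\notin F).
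\end{equation}
Here the $\varphi_v$ are continuous and almost all zero, and $\rho_v=k_0\mu_v+dd^c\varphi_v$ is a positive measure of mass $k_0$. Hence
\[
\varphi_v(y)-\int\varphi_v\,d\mu_v=-\int G_v(y,\cdot)\,d\rho_v\leq k_0\eps_v .
\]
To bound the integrals, average \eqref{compare} over the points with $t(y)^k=1/N$ and let $k\to\infty$. The roots of this equation have height tending to $0$, so the points equidistribute with respect to every $\mu_v$ \cite{CL}. They satisfy $B(y)\leq2s\langle y,y\rangle\ll s\CE$ by Lemma \ref{onepoint}(b), and $I(y,F)\geq-\eps\deg F$. Therefore $\sum_v\int\varphi_v\,d\mu_v\leq O(m^3\CE)$, and so $\sum^*_v\varphi_v(x)\leq O(m^3\CE)$.

Now take $y=x$ in \eqref{compare}. By Lemma \ref{onepoint}(a), the term $s\langle x,x\rangle$ absorbs the multiple of $h(x)$. We are left with
\[
-\langle x,Tx\rangle\leq I(x,F)+O(m^3\CE).
\]
By \eqref{expand}, $\iota_m(x,x)=-\langle x,Tx\rangle+r_m$, and \eqref{IF} finishes the proof.
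\end{proof}

\subsection{Final steps of the proof}

\begin{proof}[Proof of Proposition \ref{main}]
Suppose the conclusion is false. Then $m(x',wx'')>N^{1-\eta}$ for all conjugates $x',x''$ of $x$. There are at most $N^{2\eta}$ such pairs. Put $Q=\langle x,x\rangle$. By Lemma \ref{onepoint}(a) and \eqref{genus}, we have $h(x)\leq2Q$ and $\CE\leq2N^{-1/3}Q$.

Let $D$ be the sum of the conjugates of $x$, and take $A=N^{3\eta}$ in Lemma \ref{identities}(b). The pairings $\langle D,Z(m)D\rangle$ and $\langle D,Z(m)wD\rangle$ are at most $N^{2\eta}Q\deg Z(m)$ in absolute value. So we may truncate both series:
\begin{equation}\label{key}
\sum_{m\leq N^{4\eta}}\frac{e^{-2\pi m/A}}{m}\langle D,Z(m)D\rangle=\sum_{m\leq N^{1-\eta}}\frac{e^{-2\pi mA/N}}{m}\langle D,Z(m)wD\rangle+O(Q/N).
\end{equation}
On the right all the $c_m(x',wx'')$ vanish. By \eqref{expand} and \eqref{degZ}, the right-hand side is at most
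\[
N^{2\eta+o(1)}\,\frac{N}{A}\,\frac{Q}{\delta}\leq N^{-\eta+o(1)}Q .
\]
On the left, keep one of the terms $c_1(x',x')=1$ and discard the other non-negative terms. The left-hand side is at least
\[
e^{-2\pi/A}Q-\sum_{x',x''}\ \sum_{m\leq N^{4\eta}}\frac{\iota_m(x',x'')}{m}.
\]
If $m(x',x'')>N^{10\eta}$, Lemma \ref{far} gives $\iota_m(x',x'')\ll\sqrt m\,N^{-5\eta}Q$. These pairs contribute $O(N^{-\eta}Q)$ in total. If $m'=m(x',x'')\leq N^{10\eta}$, then (Z2) and Lemma \ref{near} give
\[
\iota_m(x',x'')\leq\iota_{mm'}(x',x')\ll N^{56\eta-1/6}Q .
\]
These pairs contribute $O(N^{59\eta-1/6}Q)=O(N^{-\eta}Q)$. So the left-hand side of \eqref{key} is at least $Q/2$ for large $N$. This is a contradiction, since $Q>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isog}]
(a) Among the conjugates of $a$ which are isogenous to $b$, choose one with $L=\deg(a,b)$ minimal, and call it $a$ again. The field $K=\BQ(a,b)$ has degree at most $d^2$. Put $L_0=(2d)^{c_1}$, where $c_1$ is so large that $L_0^\eta>16d^2$ and that Proposition \ref{main} applies for $N>L_0$. Suppose that $L>(2d)^c$, with $c$ large in terms of $c_1$.

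Let $E/K$ have invariant $a$. By Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GR},
\[
L\leq10^{13}[K:\BQ]^2\max\big\{h_{\rm Falt}(E),\log[K:\BQ],1\big\}^2 .
\]
The Faltings height is at most one twelfth of the height of $a$, plus a constant. Hence $a$ has height at least $L^{0.49}$.

If $L$ has a prime factor greater than $L_0$, call it $n$. Otherwise choose a divisor $n$ of $L$ with $L_0<n\leq L_0^2$. Put $N=4n$. As $E$ has no CM, it has a unique cyclic subgroup whose quotient has invariant $b$. This subgroup is thus defined over $K$, and so is its subgroup $C_n$ of order $n$. Choose a cyclic group $C\supset C_n$ of order $N$. The point $x=(E,C)$ of $X_0(N)$ has degree at most $6d^2\leq N^\eta$.

By Lemma \ref{green}, $N^{1/3}\CE$ is $O(L^{1/3}\log L)$ in the first case and $O(L_0^5)$ in the second. In both cases it is less than $h(x)$. Proposition \ref{main} now provides a conjugate $a'$ of $a$ which is linked to $j(wx)=j(E/C)$ by an isogeny of degree at most $N^{1-\eta}$. Passing through $E/C_n$, we get
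\[
\deg(a',b)\leq N^{1-\eta}\cdot4\cdot\frac Ln=16N^{-\eta}L<L .
\]
This contradicts the minimality of $L$.

(b) Take $o$ as in Lemma \ref{level}; it has degree at most $d$. By (a) there are $o',o''\in\CG o$ with $\deg(o',a)\leq(2d)^c$ and $\deg(o'',b)\leq(2d)^c$. Since $\deg(o',o'')\leq M(a)$, the bound follows.
\end{proof}

\section{Proof of Theorem \ref{thm:ZP}}\label{sec:ZP}

The argument of this section is that of Habegger and Pila \cite{HP2}. They assume large Galois orbits for all optimal points, so we give the details for our restricted set of points. Let $\CF\subset\BH$ be the usual fundamental domain, on which $j$ is definable in $\BR_{\rm an,exp}$. We use four known results.

\begin{enumerate}
\item[(F1)] \cite[Lemma 5.2]{HP1} If $z,z'\in\CF$ and $\Phi_N(j(z),j(z'))=0$, then $z'=\gamma z$ for some $\gamma\in\GL_2^+(\BQ)$ of multiplicative height bounded by a polynomial in $N$.

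\item[(F2)] \cite[Corollary 7.2]{HP2} Let $\mathcal S\subset\BR^p\times\BR^q$ be definable and let $\epsilon>0$. There is $c'$ such that the following holds for $T\geq1$. Take a set of points $(y,z)\in\mathcal S$ such that the coordinates of $y$ have degree at most $2$ and multiplicative height at most $T$. Suppose that $z$ takes more than $c'T^\epsilon$ values on it. Then $\mathcal S$ contains a continuous path $(y(r),z(r))_{0\leq r\leq1}$, analytic for $0<r<1$, such that $y(r)$ is semi-algebraic, $z(r)$ is not constant, and $z(0)$ is one of these values.

\item[(F3)] \cite{PT} Let $z_1,\dots,z_k$, with $k\geq1$, be non-constant holomorphic maps from a disc to $\BH$, pairwise inequivalent under $\GL_2^+(\BQ)$. Then the $z_i$ and the $j(z_i)$ generate a field of transcendence degree at least $k+1$ over $\BC$.

\item[(F4)] \cite[\S\S4 and 6]{HP2}, with \cite{PT}. Let $W$ be optimal in $V$, and let $S$ be the set of coordinates which are constant on $W$. The smallest weakly special subvariety containing $W$ is $\{a\}\times T$, where $a\in Y(1)^S$ and $T$ belongs to a finite set of special subvarieties depending only on $V$.
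\end{enumerate}

For a point $P\in\Qbar^n$, let $d(P)=[\BQ(P):\BQ]$ and let $M(P)$ be the largest level of a coordinate.

\begin{prop}\label{points}
Let $V\subset Y(1)^n$ be irreducible and defined over $\Qbar$, and let $A\geq0$. Then $V$ has only finitely many optimal points $P$ with $M(P)\leq(2d(P))^A$.
\end{prop}

\begin{proof}
Constants may now depend on $V$ and $A$. We may fix the set $S_0$ of CM coordinates of $P$, and the partition $S_1,\dots,S_s$ of the other coordinates into isogeny classes. Then $\dfc(P)=s$. Put $d=d(P)$.

By Siegel's lower bound for class numbers, the discriminants of the CM coordinates are bounded by a polynomial in $d$. By Theorem \ref{thm:isog}(b), so are the degrees $\deg(P_i,P_k)$ within each class. For bounded $d$ there are thus finitely many possibilities for $\langle P\rangle$, and hence for $P$, which is a component of $V\cap\langle P\rangle$. So we may assume that $d$ is large.

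Choose an index $i_l\in S_l$ for $1\leq l\leq s$. Let $\mathcal S$ be the set of pairs $(y,z)$, where $z\in\CF^n$ and $j(z)\in V$, such that
\[
z_i=y_i\in\BH\quad(i\in S_0),\qquad z_i=y_iz_{i_l}\ \text{ with }\ y_i\in\GL_2^+(\BR)\quad(i\in S_l).
\]
The point $P$ has $\gg d$ conjugates over a field of definition of $V$, and they are all optimal. A quadratic point of $\CF$ has height polynomial in its discriminant. So by (F1) each conjugate gives a point of $\mathcal S$ in which $y$ has degree at most $2$ and height polynomial in $d$. For large $d$, (F2) provides a path such that $P'=j(z(0))$ is a conjugate of $P$.

Let $W\subset V$ be the Zariski closure of the image of $j(z(r))$. It is irreducible, has positive dimension, and contains $P'$. Let $s'$ be the number of classes among $S_1,\dots,S_s$ which contain an index $i$ with $z_i(r)$ constant. Let $k$ be the number of $\GL_2^+(\BQ)$-classes among the non-constant $z_i(r)$. The constant coordinates of $W$ are those of $P'$, so $\dim\langle W\rangle\leq k+s'$.

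The coordinates of $y(r)$ have transcendence degree at most $1$. Hence those of $z(r)$ have transcendence degree at most $1+s-s'$. Extend the path holomorphically near an interior point and apply (F3). We get
\[
k+1\leq1+s-s'+\dim W .
\]
Thus $\dfc(W)\leq s=\dfc(P')$, which contradicts the optimality of $P'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ZP}]
Let $W$ be optimal, with constant coordinates of level at most $M$. By (F4) we may fix $S$ and $T$. Then $\langle W\rangle=\langle a\rangle\times T$, and $W$ is a component of the fibre over $a$ of the projection
\[
\pi:V\cap\big(Y(1)^S\times T\big)\longrightarrow Y(1)^S .
\]
Partition $Y(1)^S$ into finitely many irreducible locally closed subvarieties, defined over $\Qbar$, above each of which $\pi$ is flat. Let $U$ be the one containing $a$. We claim that $a$ is optimal in $\overline U$.

If not, there is an irreducible $B\subset\overline U$ through $a$, with $\dim B>0$ and $\dfc(B)\leq\dfc(a)$. By flatness, $W$ lies in an irreducible subvariety $W'\subset\pi^{-1}(B)$ of dimension $\dim W+\dim B$. As $\langle W'\rangle\subset\langle B\rangle\times T$, we have
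\[
\dfc(W')\leq\dfc(B)+\dim T-\dim W\leq\dfc(W).
\]
This contradicts the optimality of $W$, and proves the claim. By Proposition \ref{points} there are finitely many possibilities for $a$, and hence for $W$.

For the last assertion, a point on a special subvariety of codimension greater than $\dim V$ has defect less than $\dfc(V)$. It therefore lies in an optimal subvariety other than $V$. If its coordinates have odd degree, they have level $1$ by Lemma \ref{level}, so this subvariety belongs to a finite set.
\end{proof}

\section{Uniform bounds for isogeny classes}\label{sec:ML}

\begin{proof}[Proof of Theorem \ref{thm:ML}]
Put $\Sigma=\Sigma_1\times\dots\times\Sigma_n$. We argue by induction on $\dim V$, and may assume that $V$ is not weakly special. By B\'ezout's theorem it suffices to find a polynomial, of degree bounded in terms of $n,D,M$, which vanishes on $V\cap\Sigma$ but not on $V$.

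Discard the coordinates which are constant on $V$. Keep only one coordinate from each family which is linked by modular equations on $V$. After this projection we may assume that $V$ has no constant coordinate and satisfies no modular equation. Since the original $V$ was not weakly special, we still have $\dim V<n$. So $V$ lies in a hypersurface of degree at most $D$.

Let $k=\binom{n+D}{n}+n$. Let $\mathcal V\subset Y(1)^{nk}$ be the set of $k$-tuples of points which lie on a common hypersurface of degree at most $D$. It is Zariski closed, defined over $\BQ$, and has codimension greater than $n$. A point of $(V\cap\Sigma)^k$ lies on $\mathcal V$ and has defect at most $n$.

By Theorem \ref{thm:ZP}, applied to the components of $\mathcal V$, such a point lies in one of finitely many subvarieties of $\mathcal V$ of defect at most $n$. Each of these is contained in a proper special subvariety. So there is a polynomial $G$, depending only on $n,D,M$, which vanishes on $(V\cap\Sigma)^k$ and is a product of modular polynomials in two coordinates and of polynomials in one coordinate. None of these factors vanishes identically on the irreducible variety $V^k$, so $G$ does not either.

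Let $r<k$ be maximal such that $G(P_1,\dots,P_r,\cdot)$ is not identically zero on $V^{k-r}$ for some $P_1,\dots,P_r\in V\cap\Sigma$. For general $Q_{r+2},\dots,Q_k\in V$, the polynomial
\[
G(P_1,\dots,P_r,\,\cdot\,,Q_{r+2},\dots,Q_k)
\]
is not identically zero on $V$. By the maximality of $r$ it vanishes on $V\cap\Sigma$.
\end{proof}

\section{What remains of the conjecture?}\label{sec:remains}

Our method says nothing about a point of $X_0(N)$ which is conjugate to its image under $w$. Its trace lies in the part of $J_0(N)$ where all central values vanish, and Lemma \ref{identities}(b) is then a formal consequence of \eqref{fricke}. Such points account for the factor $M(a)$ in Theorem \ref{thm:isog}(b), and they are the only remaining obstacle.

Indeed, suppose that $M(a)\leq(2[\BQ(a):\BQ])^A$ for some $A$ and all $a\in\Qbar$. This is a polynomial form of the boundedness conjecture of Elkies \cite{Elk}. Proposition \ref{points} then applies to every optimal point, and the proof in Section \ref{sec:ZP} gives the whole Zilber--Pink conjecture for subvarieties of $Y(1)^n$ defined over $\Qbar$. We do not know how to prove this bound.

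\end{document}
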